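\documentclass[a4paper,10pt]{article}
\usepackage[margin=0.85in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\e}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\im}{\mathrm{i}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sD}{\mathsf{D}}
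\newcommand{\sH}{\mathsf{H}}
\newcommand{\ap}{\mathrm{ap}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Validity of Whitham's modulation equations\\ for deep water waves of any amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Whitham's modulation equations correctly describe slowly varying trains of two-dimensional water waves in infinite depth, with or without surface tension. Neither the waves nor their modulations are assumed to be small. Given a nondegenerate family of periodic traveling waves and real analytic periodic data for the modulation equations, we construct solutions of the full free boundary Euler equations which are modulated on the length scale $1/\e$, exist for a time of order $1/\e$, and stay within $\cO(\e)$ of the predicted wave train, up to a bounded slowly varying phase shift. No spectral stability is required, and the modulation equations may be hyperbolic or elliptic. The result applies to all Stokes waves on the global branch outside a discrete set. It also applies to both branches of Wilton ripples of order two, whose modulation equations we show to be strictly hyperbolic.

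The proof rests on an exact conservation law for the wave action in two-scale conformal variables. We use it to build an approximate solution with an error of size $e^{-\gamma/\e}$, small enough to withstand the growth caused by unstable spectral isolas. The main obstacle is the presence of long gravity waves, which oscillate faster than the modulation. We control them by integrating in complex time.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

In deep water, periodic traveling waves come in families with two parameters, the wave number and the amplitude. Whitham \cite{Wh65,Wh67} proposed that a long train of such waves, along which the parameters vary slowly, evolves according to a first-order system obtained by averaging the Lagrangian over one oscillation. Lighthill \cite{Li} found that this system is elliptic for small gravity waves in deep water, which predicts the instability observed by Benjamin and Feir \cite{BF}. Whitham's equations have since become the standard description of wave trains of finite amplitude. To our knowledge, their derivation from the Euler equations has remained formal.

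Rigorous work on the modulation of water waves has concentrated on small amplitudes, and mostly on the linearized problem. The Benjamin--Feir instability was proved by Bridges and Mielke \cite{BrM} in finite depth and by Nguyen and Strauss \cite{NS} in infinite depth, and the spectrum near the origin was described by Berti, Maspero and Ventura \cite{BMV1}. It is now known that the unstable spectrum also contains closed curves detached from the origin, called isolas \cite{BMV4,BCMV}. Recently Hsiao, Maspero, Pasquali and Sun \cite{HMPS} studied the resonant gravity--capillary waves known as Wilton ripples. On one of the two branches they found isolas very close to the origin, although the two eigenvalues closest to the origin remain purely imaginary in the range they consider.

Such isolas are a serious obstacle to a nonlinear theory. A modulation of length $1/\e$ evolves over times of order $1/\e$. An isola amplifies errors at a rate independent of $\e$, hence by a factor $e^{C/\e}$ over such times. No expansion to a finite order in $\e$ can withstand this growth.

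\paragraph{Nonlinear modulation of periodic waves.}
In this paper we justify Whitham's equations in spite of these instabilities. We fix the gravity $g>0$ and the surface tension $\kappa\ge0$, and use conformal variables \cite{DKSZ}. The free surface is the curve $Z=x+\im y$, parametrized by $\alpha\in\R$, and $\psi$ is the trace of the velocity potential. The functions $y,\psi$ are periodic in $\alpha$. Let $\cH:=-\im\operatorname{sgn}(D)$ be the Hilbert transform, so that $|D|=\cH\pa_\alpha$, and set
\[
x:=\alpha+\cH y,\qquad Q:=\psi-\im\cH\psi,\qquad J:=|Z_\alpha|,\qquad
\chi:=\frac{x_\alpha y_{\alpha\alpha}-y_\alpha x_{\alpha\alpha}}{J^3},\qquad R:=\frac{Q_\alpha}{Z_\alpha}.
\]
Then $Z$ and $Q$ extend holomorphically to the lower half-plane, $\chi$ is the curvature, and $\overline R$ is the fluid velocity. The water wave equations are
\begin{equation}\label{WW}
\left\{\begin{aligned}
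\cK&:=x_\alpha y_t-y_\alpha x_t-|D|\psi=0,\\
\cB&:=\psi_t-\frac{x_\alpha x_t+y_\alpha y_t}{J^2}\,\psi_\alpha+\frac{\psi_\alpha^2-(|D|\psi)^2}{2J^2}+gy-\kappa\chi=0 .
\end{aligned}\right.
\end{equation}
Traveling waves have the form $y=Y(\theta)$, $\psi=c\,\cH Y(\theta)$, where $\theta=k\alpha-\omega t\in\T:=\R/2\pi\Z$ and $c:=\omega/k$. For them \eqref{WW} reduces to
\begin{equation}\label{steady}
\cB_0(Y,k,\omega):=\frac{c^2}{2}\big(J^{-2}-1\big)+gY-\kappa\chi=0,\qquad Z_\alpha=1+k\big(|D|Y+\im Y_\theta\big).
\end{equation}
By a \emph{wave} we mean a smooth, even, nonconstant solution of \eqref{steady} with $k,\omega>0$, such that $Z$ is injective and $Z_\alpha\neq0$ in the closed lower half-plane. Overhanging profiles are allowed. Waves are critical points of the averaged Lagrangian
\begin{equation}\label{lagr}
\cL(Y,k,\omega):=\frac{\omega^2}{2k}\av{Y|D|Y}-\frac g2\av{Y^2x_\alpha}-\kappa\av{J-1},
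\end{equation}
where $\av{\cdot}$ is the mean in $\theta$. The \emph{wave action} is $I:=\pa_\omega\cL=c\av{Y|D|Y}$.

\begin{definition}\label{def:nd}
A wave is \emph{nondegenerate} if the only solutions $(\dot Y,\dot\omega)$ of the linearized equations $\dot\cB_0=0$, $\dot I=0$, at fixed $k$, are the multiples of the translation mode $(Y_\theta,0)$.
\end{definition}

Every nondegenerate wave belongs to a family $(k,I)\mapsto\big(Y(\cdot\,;k,I),\omega(k,I)\big)$ of nondegenerate waves, which is real analytic with values in every Sobolev space (Lemma \ref{lem:border}). For such a family, defined on an open set $\cP\subset\R^2$, Whitham's equations for the unknowns $(k,I)(X,T)$ are
\begin{equation}\label{Wh}
\pa_Tk+\pa_X\omega=0,\qquad \pa_TI-\pa_X(\pa_k\cL)=0 .
\end{equation}
Here $\pa_k\cL$ is the partial derivative of \eqref{lagr}, evaluated at the wave with parameters $(k,I)$. The phase $\Theta$ of a solution is defined by $\Theta_X=k$, $\Theta_T=-\omega$, $\Theta(0,0)=0$. We write $\mathbf W(\theta;k,I)$ for the triple $(y,Z_\alpha,R)$ of the wave with parameters $(k,I)$.

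\begin{theorem}[Validity of Whitham's equations]\label{thm:main}
Let $g>0$, $\kappa\geq0$ and $m\in\N$. Consider a real analytic family of nondegenerate waves defined on $\cP$. Let $(k^0,I^0)\colon\T\to\cP$ be real analytic, and let $\bar k$ be the mean of $k^0$. There exist $T_0,\e_0,\gamma,C>0$, $m'\in\N$, and a real analytic solution $(k,I)$ of \eqref{Wh} on $\T\times[0,T_0]$ with data $(k^0,I^0)$, such that the following holds whenever $0<\e<\e_0$ and $\bar k/\e\in\N$.

\smallskip\noindent{\bf Approximation.}
The equations \eqref{WW} have a smooth solution, $2\pi/\e$-periodic in $\alpha$ and defined for $0\le t\le T_0/\e$, whose surface does not intersect itself, and which satisfies $|x-\alpha|\le C$ and
\begin{equation}\label{approx}
\sup_{0\le t\le T_0/\e}\Big\|(y,Z_\alpha,R)(\cdot,t)-\mathbf W\Big(\frac{\Theta}{\e}+\Theta_1;\,k,I\Big)\Big\|_{C^m(\R)}\le C\e .
\end{equation}
The functions $k,I,\Theta,\Theta_1$ are evaluated at $(X,T)=(\e\alpha,\e t)$. The phase correction $\Theta_1$ depends on $\e$, vanishes at $T=0$, and satisfies $\|\Theta_1\|_{C^m(\T\times[0,T_0])}\le C$.

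\smallskip\noindent{\bf Persistence.}
The same conclusions hold for every smooth $2\pi/\e$-periodic initial datum $(y,\psi)$ within distance $e^{-\gamma/\e}$, in $H^{m'}$, of the initial datum of that solution.
\end{theorem}

The second result shows that the classical waves satisfy the hypothesis.

\begin{theorem}[Nondegenerate waves]\label{thm:ex}
The following waves are nondegenerate.
\begin{enumerate}
\item For $\kappa\ge0$, the waves of small amplitude with wave number $k$, provided $g\neq j\kappa k^2$ for all integers $j\ge2$.
\item For $\kappa=0$, all Stokes waves on the global bifurcation curve of \cite{BT}, except for a discrete set of values of the curve parameter.
\item For $g=k=1$ and $\kappa=\frac12$, both branches of Wilton ripples $Y=a\big(\cos\theta\pm\frac12\cos2\theta\big)+\cO(a^2)$, for small $a>0$. At these waves the system \eqref{Wh} is strictly hyperbolic, with characteristic speeds
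\begin{equation}\label{speeds}
\tfrac56\,\mathtt c+\cO(a),\qquad \tfrac{19}{18}\,\mathtt c+\cO(a),\qquad \mathtt c:=\sqrt{3/2}.
\end{equation}
\end{enumerate}
\end{theorem}

Some remarks on these statements follow.

\smallskip\noindent\emph{1. Amplitude and time scale.}
The small parameter $\e$ is the ratio between the length of one wave and the length of the modulation, up to a constant. It is unrelated to the amplitude. The data $(k^0,I^0)$ may range over any compact part of $\cP$. Over the time $T_0/\e$, which contains a number of wave periods of order $1/\e$, the wave number and the amplitude change by amounts that do not depend on $\e$.

\smallskip\noindent\emph{2. Wilton ripples.}
On both branches, long analytic modulations propagate according to a hyperbolic system, even though the positive branch is spectrally unstable \cite{HMPS}. The two speeds in \eqref{speeds} differ by $\frac29\mathtt c$. This agrees with the stable $2\times2$ block in the normal form of \cite{HMPS}, whose eigenvalues differ by $\frac29\im\,\mathtt c\,\mu$ at leading order, $\mu$ being the Floquet exponent.

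\smallskip\noindent\emph{3. Limitations.}
The modulation is analytic, the initial data of \eqref{WW} are prepared to exponential accuracy, and $T_0$ may be shorter than the lifespan of the solution of \eqref{Wh}. The first restriction is natural, since \eqref{Wh} is ill-posed in Sobolev spaces when it is elliptic. The other two reflect the amplification of errors described above. We do not treat finite depth or transverse modulations.

\smallskip\noindent{\bf Strategy of the proof.}
We look for a solution depending on the fast phase $\theta$ and on the slow variables $X,T$, as in the formal method of Luke \cite{Luke}. In conformal variables the only nonlocal operator is $\cH$. It acts on such functions through a fixed Fourier multiplier, up to an exponentially small error. The resulting two-scale equations have an exact conservation law for the wave action (Lemma \ref{lem:action}), in the spirit of Hayes \cite{Hayes}. We impose this law in place of the solvability condition due to translation invariance, and we integrate it in time.

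We then solve the two-scale equations in a scale of spaces of holomorphic functions. In these spaces $\pa_T^{-1}\pa_X$ is small, and $\e\pa_X$, $\e\pa_T$ are small at the cost of a loss $\cO(\e)$ in the width of the domain. We can therefore halve the error $\cO(1/\e)$ times. This counting goes back to Neishtadt \cite{Ne}.

Infinite depth causes a specific difficulty. The modulation forces a mean flow $\varphi$, which obeys
\[
\Big(|D_X|+\frac\e g\,\pa_T^2\Big)\varphi=f .
\]
Inverting this operator by a power series in $\e$ costs two derivatives per order. That leads only to an error $e^{-\gamma/\sqrt\e}$, which is too large. We invert it instead by integrating from the corners of a square in the complex $T$-plane, a device from the theory of singularly perturbed ordinary differential equations \cite{Wa}. The inverse so obtained is bounded uniformly in $\e$ (Lemma \ref{lem:long}).

Finally, we show that the distance to an exact solution grows at most like $e^{Ct}$, with $C$ independent of the period. This estimate uses the formulation of Wu \cite{Wu} and Hunter, Ifrim and Tataru \cite{HIT}, and an energy built on the curvature, as in Shatah and Zeng \cite{SZ08}. The plan of compensating an exponential growth by an exponentially accurate approximation is taken from G\'erard's work on the semiclassical Schr\"odinger equation \cite{Ge}.

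\paragraph{Comparison with earlier validity results.}
For the KdV equation, Whitham's equations are accessible by inverse scattering, starting from the work of Lax and Levermore \cite{LL}. For nonlinear Schr\"odinger equations they were justified by D\"ull and Schneider \cite{DS}, Bridges, Kostianko and Schneider \cite{BKS}, and Bridges, Kostianko and Zelik \cite{BKZ}. These three works use a phase invariance which turns the periodic waves into constant states. Water waves have no such invariance. For classes of Hamiltonian equations without it, the link between Whitham's system and the spectrum near the origin was established by Benzoni-Gavage, Noble and Rodrigues \cite{BNR}.

For the Euler equations, the nonlinear modulation results that we know concern small amplitudes, where the modulation is governed by the cubic Schr\"odinger equation \cite{TW,DSW,IT}. They include the nonlinear instability of small Stokes waves, proved by Chen and Su \cite{ChenSu}. In the presence of surface tension, Shatah and Zeng \cite{SZ26} construct unstable manifolds of spectrally unstable waves. These describe solutions near one fixed wave, whereas the solutions in Theorem \ref{thm:main} pass through a whole family.

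\section{Periodic waves and their linearized operator}\label{sec:waves}

\begin{itemize}
\item {\bf Notation.} We set $d:=1$ if $\kappa>0$ and $d:=0$ if $\kappa=0$. The integer $s$ is a large Sobolev index in the variable $\theta$, and $H^s_0$ is the subspace of $H^s(\T)$ of functions with zero mean. A periodic function is called \emph{holomorphic} if it has no positive frequencies. Constants $C,\gamma>0$ never depend on $\e$.
\end{itemize}

Let $Y$ be such that $Z_\alpha$ has no zeros in the closed lower half-plane. For a variation $\dot Y$, put $\dot Z:=(\cH+\im)\dot Y$. The quotient $\dot Z/Z_\alpha$ is holomorphic with mean $\im\av{\dot Y}$. Using this, and integrating by parts in \eqref{lagr}, we get
\begin{equation}\label{grad}
\pa_Y\cL[\dot Y]=-\big\langle\cB_0\,\Im(\overline{Z_\alpha}\,\dot Z)\big\rangle .
\end{equation}
The map $\dot Y\mapsto\Im(\overline{Z_\alpha}\dot Z)=J^2\Im(\dot Z/Z_\alpha)$ is invertible. Hence \eqref{steady} is equivalent to $\pa_Y\cL=0$. The choices $\dot Y=Y_\theta$ and $\dot Y=1$ in \eqref{grad} give
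\begin{equation}\label{ids}
\av{\cB_0\,Y_\theta}=0\quad\text{for every }Y,\qquad\qquad \av{Yx_\alpha}=0\quad\text{for every wave.}
\end{equation}

\begin{lemma}\label{lem:border}
At any wave, the operator
\[
\sL_0\colon H^{s+1}\times\R^2\to H^{s-d}\times\R^2,\qquad
\sL_0(\dot Y,\dot\omega,\dot\lambda):=\big(\dot\cB_0-\dot\lambda Y_\theta,\ \av{\dot YY_\theta},\ \dot I\big),
\]
is Fredholm of index zero. It is invertible if and only if the wave is nondegenerate. In that case the wave belongs to a real analytic family of nondegenerate waves parametrized by $(k,I)$.
\end{lemma}

\begin{proof}
Modulo compact operators, $\pa_Y\cB_0[\dot Y]$ equals $-c^2J^{-2}\Re(\dot Z_\alpha/Z_\alpha)$ if $\kappa=0$, and $-\kappa kJ^{-1}\pa_\theta\Im(\dot Z_\alpha/Z_\alpha)$ if $\kappa>0$. The map $\dot Y\mapsto\dot Z_\alpha/Z_\alpha$ is an isomorphism from $H_0^{s+1}$ onto the holomorphic functions in $H^s$ with zero mean. So in both cases the principal part has a one-dimensional kernel and a one-dimensional cokernel. This proves the Fredholm property. It also shows that the kernel of $\sL_0$ consists of smooth functions, and so does not depend on $s$.

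Differentiating the first identity in \eqref{ids} at a wave gives $\av{\dot\cB_0Y_\theta}=0$. Thus $\dot\lambda=0$ on the kernel of $\sL_0$, and this kernel is trivial exactly when Definition \ref{def:nd} holds. The last claim follows from the analytic implicit function theorem in the space of even functions.
\end{proof}

\section{The Two-Scale Equations}\label{sec:two}

We consider functions of $(\theta,X,T)$, periodic in $\theta$ and $X$. Given $k(X,T)$ and $\omega(X,T)$ with $k_T+\omega_X=0$, we set
\begin{equation}\label{ops}
\sD_\alpha:=k\pa_\theta+\e\pa_X,\qquad \sD_t:=-\omega\pa_\theta+\e\pa_T,\qquad \sH f:=\cH_\theta f+\cH_X\av f .
\end{equation}
These three operators commute with one another and with $\pa_\theta$. Our ansatz is
\begin{equation}\label{ansatz}
y=Y(\theta,X,T)-\frac1g\,\varphi_T(X,T),\qquad \psi=\Psi(\theta,X,T)+\frac1\e\,\varphi(X,T),\qquad x=\frac X\e+\sH y,
\end{equation}
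with $\av\Psi=0$. In this section and in Section \ref{sec:iter}, the subscripts $\alpha,t$ stand for $\sD_\alpha,\sD_t$, and $\cK,\cB$ are the expressions in \eqref{WW} with $|D|$ replaced by $\sH\sD_\alpha$. The ansatz is chosen so that $\psi_t+gy=\sD_t\Psi+gY$.

Define $N^\alpha:=x_\alpha y_\theta-y_\alpha x_\theta$, $N^t:=x_ty_\theta-y_tx_\theta$, $M:=\av{x_\theta Y}$, and
\begin{equation}\label{IJ}
\cI:=-\av{\Psi N^\alpha}-\varphi_XM,\qquad
\cJ:=\Big\langle\Psi N^t+\frac12\Psi|D_\theta|\Psi+\frac g2x_\theta Y^2+\kappa\,\frac{x_\alpha x_\theta+y_\alpha y_\theta}{J}\Big\rangle .
\end{equation}

\begin{lemma}[Conservation of wave action]\label{lem:action}
Suppose that all the functions are real and that, for each $(X,T)$, the holomorphic extension in $\theta$ of $Z_\alpha$ has no zeros. Then, with $\mathsf t':=\Re(Z_\theta/Z_\alpha)$,
\begin{equation}\label{noether}
\big\langle\cK\,(\psi_\theta-\mathsf t'\psi_\alpha)-\cB\,N^\alpha\big\rangle=\e\big(\pa_T\cI+\pa_X\cJ\big).
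\end{equation}
\end{lemma}

\begin{proof}
Write $Z_t/Z_\alpha=\mathsf t+\im\mathsf n$ and $Z_\theta/Z_\alpha=\mathsf t'+\im\mathsf n'$. Then $N^\alpha=J^2\mathsf n'$, $N^t=J^2(\mathsf t\mathsf n'-\mathsf n\mathsf t')$ and $x_\alpha y_t-y_\alpha x_t=J^2\mathsf n$. The function averaged in \eqref{noether} is therefore
\[
\big[\Psi_\theta J^2\mathsf n+\Psi_\alpha N^t-\Psi_tN^\alpha\big]+\big[\varphi_XN^t-gYN^\alpha\big]-\Psi_\theta\,\sH\psi_\alpha+\kappa\chi N^\alpha-\frac12\Im\frac{Q_\alpha^2Z_\theta}{Z_\alpha}.
\]
The last term has zero mean in $\theta$, because $Q_\alpha$ and $1/Z_\alpha$ are holomorphic and $Z_\theta$ has only negative frequencies. For the other terms we use
\[
\av{\sD_\alpha f}=\e\pa_X\av f,\qquad \av{h_\theta\,\sD_\alpha f-f_\theta\,\sD_\alpha h}=\e\pa_X\av{h_\theta f},
\]
and the analogous rules for $\sD_t$.

Since $\pa_\theta(J^2\mathsf n)+\sD_\alpha N^t-\sD_tN^\alpha=0$, the first bracket has mean $\e\pa_X\av{\Psi N^t}-\e\pa_T\av{\Psi N^\alpha}$. Next, $\av{N^t}=-\e M_T$, and $y_\alpha=\sD_\alpha Y-\e\varphi_{XT}/g$ gives
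\[
\av{YN^\alpha}=-\frac\e2\pa_X\av{x_\theta Y^2}+\frac\e g\varphi_{XT}M .
\]
So the second bracket has mean $\frac{\e g}2\pa_X\av{x_\theta Y^2}-\e\pa_T(\varphi_XM)$. Moreover
\[
-\av{\Psi_\theta\,\sH\psi_\alpha}=-\e\av{\Psi_\theta\,\cH_\theta\Psi_X}=\frac\e2\pa_X\av{\Psi|D_\theta|\Psi}.
\]
Finally, $\chi N^\alpha=x_\theta\sD_\alpha(x_\alpha/J)+y_\theta\sD_\alpha(y_\alpha/J)=\sD_\alpha\big((x_\alpha x_\theta+y_\alpha y_\theta)/J\big)-J_\theta$. Adding these contributions gives \eqref{noether}.
\end{proof}

\paragraph{The system to be solved.}
Let $Y^0(\theta,X)$ and $\omega^0(X)$ be the wave with parameters $(k^0,I^0)(X)$, and let $\Psi^0:=(\omega^0/k^0)\cH_\theta Y^0$. We introduce an auxiliary scalar $\lambda(X,T)$. The unknowns are $\varphi$ and
\[
v:=(Y,\Psi,\omega,\lambda),\qquad\text{with values in }H^{s+1}\times H^{s+1}_0\times\C^2 .
\]
Writing $\pa_T^{-1}:=\int_0^T$, we define
\begin{equation}\label{kdef}
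k:=k^0-\pa_T^{-1}\pa_X\omega,
\end{equation}
so that $k_T+\omega_X=0$ always holds. We want to make small the residual
\begin{equation}\label{F}
\sF(v,\varphi):=\Big(\cK-\av\cK,\ \ \cB-\lambda Y^0_\theta,\ \ \av{YY_\theta^0},\ \ \cI-I^0+\pa_T^{-1}\pa_X\cJ,\ \ \av\cK\Big),
\end{equation}
which takes values in $H_0^s\times H^{s-d}\times\C^3$. Lemma \ref{lem:action} will then show that $\lambda$ is small as well.

To describe the structure of $\sF$, set
\begin{equation}\label{PS}
P:=\big(\varphi_X,\ \e\varphi_{XT},\ \e\varphi_{TT}\big),\qquad
S:=\big(\e Y_X,\ \e Y_T,\ \e\Psi_X,\ \e\Psi_T,\ \e k_X,\ \e^2Y_{XX},\ \e\pa_XP_2\big),
\end{equation}
and call $z:=(v,k,P,\cH_XP,S,\cH_XS)$ the \emph{jet} of $(v,\varphi)$. We have
\begin{gather*}
y_\alpha=kY_\theta+\e Y_X-P_2/g,\qquad y_t=-\omega Y_\theta+\e Y_T-P_3/g,\qquad \psi_\alpha=k\Psi_\theta+\e\Psi_X+P_1,\\
y_{\alpha\alpha}=k^2Y_{\theta\theta}+\e k_XY_\theta+2k\e Y_{X\theta}+\e^2Y_{XX}-\e\pa_XP_2/g,
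\end{gather*}
and $x_\alpha-1$, $x_t$, $x_{\alpha\alpha}$ are the images under $\sH$ of $y_\alpha$, $y_t$, $y_{\alpha\alpha}$. Hence, at each point $(X,T)$, the quantities $\cK,\cB,\cI,\cJ$ depend only on $z(X,T)$, and they do not depend explicitly on $\e$. Thus
\begin{equation}\label{FG}
\sF=\sG(X,z)+\big(0,0,0,\pa_T^{-1}\pa_X\cJ(z),0\big),
\end{equation}
where $\sG$ and $\cJ$ are holomorphic maps between Banach spaces near
\[
z^0(X):=(v^0,k^0,0,0,0,0),\qquad v^0:=(Y^0,\Psi^0,\omega^0,0).
\]
Note that $\sG(X,z^0(X))=0$.

\begin{lemma}\label{lem:structure}
Let $\sG'$ be the derivative of $\sG$ at $z^0(X)$.
\begin{enumerate}
\item The derivative $\sL(X)$ of the first four components of $\sG$ with respect to $v$ is invertible.
\item The last component of $\sG'$ vanishes in the directions $v$ and $k$. In the direction $(P,\cH_XP)$ given by a function $\varphi$, it equals $-\cW\varphi$, where $\cW:=|D_X|+\frac\e g\pa_T^2$.
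\item If $P=S=0$ and $\cK=0$, then $\Psi=c\cH_\theta Y$, $\cB=\cB_0$, $\cI=\pa_\omega\cL$ and $\cJ=-\pa_k\cL$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $P=S=0$, then $N^\alpha=Y_\theta$, $N^t=0$ and $\cK=-k|D_\theta|(\Psi-c\cH_\theta Y)$. In particular $\av\cK=0$. Item 3 follows by comparing \eqref{IJ} with \eqref{lagr}. If we take $\Psi-c\cH_\theta Y$ as unknown in place of $\Psi$, then $\sL(X)$ becomes triangular, with diagonal blocks $-k^0|D_\theta|$ and $\sL_0$. Item 1 follows from Lemma \ref{lem:border}. At $z^0$ we have $\av{x_\alpha}=1$ and $\av{y_\alpha}=\av{y_t}=\av{x_t}=0$. So the derivative of $\av\cK$ in the direction of $P$ is $-P_3/g-\cH_XP_1=-\cW\varphi$, which proves item 2.
\end{proof}

\section{Exponentially Accurate Solutions}\label{sec:iter0}

\subsection{Solution of the two-scale equations}\label{sec:iter}

Fix $\rho>0$ so small that, in the strip $|\Im X|\le4\rho$, the functions $z^0(X)$ and $\sL(X)^{-1}$ are holomorphic and bounded, $\Re k^0$ has a positive lower bound, and $\sG,\cJ$ are holomorphic and bounded on balls of a fixed radius around $z^0(X)$. Let $\nu\in(0,1)$ be a small parameter, and write $|T|_1:=|\Re T|+|\Im T|$. For $\rho\le\sigma\le3\rho$ let $\bA_\sigma$ be the space of series $f=\sum_{j\in\Z}f_j(T)e^{\im jX}$, with coefficients holomorphic in the square $D_\sigma:=\{|T|_1<\nu\sigma\}$ and valued in a Banach space, such that
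\[
\|f\|_\sigma:=\sum_{j\in\Z}\ \sup_{T\in D_\sigma}e^{|j|(\sigma-|T|_1/\nu)}\|f_j(T)\|<\infty .
\]
All the operations below preserve the property of being real for real $X,T$.

\begin{lemma}\label{lem:spaces}
The norm $\|\cdot\|_\sigma$ is submultiplicative, $\|\cH_Xf\|_\sigma\le\|f\|_\sigma$, and
\begin{equation}\label{derivs}
\|\pa_T^{-1}\pa_Xf\|_\sigma\le\nu\|f\|_\sigma,\qquad
\|\pa_Xf\|_{\sigma-\Delta}\le\frac1\Delta\|f\|_\sigma,\qquad
\|\pa_Tf\|_{\sigma-\Delta}\le\frac{2}{\nu\Delta}\|f\|_\sigma .
\end{equation}
There are $C,r_0>0$, independent of $\nu$ and $\sigma$, such that if $z,\tilde z$ lie within distance $r\le r_0$ of $z^0$ in $\bA_\sigma$, then $\|\cJ(z)\|_\sigma\le C$ and
\begin{equation}\label{taylor}
\|\sG(\tilde z)-\sG(z)-\sG'(\tilde z-z)\|_\sigma\le Cr\|\tilde z-z\|_\sigma,\qquad
\|\cJ(\tilde z)-\cJ(z)\|_\sigma\le C\|\tilde z-z\|_\sigma .
\end{equation}
\end{lemma}

\begin{proof}
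For each $T\in D_\sigma$ the weight is submultiplicative in $j$, which gives the first claim. The first bound in \eqref{derivs} follows by integrating along the segment $[0,T]$, since $|j||T|\int_0^1e^{|j|\xi|T|_1/\nu}\de\xi\le\nu e^{|j||T|_1/\nu}$. The second follows from $|j|e^{-|j|\Delta}\le1/\Delta$. The third is Cauchy's estimate on a disk of radius $\nu\Delta/2$.

Now expand $\sG$ and $\cJ$ in Taylor series around $z^0(X)$. The $l$-linear coefficient is holomorphic and bounded by $C^{l+1}$ in $|\Im X|\le4\rho$. Hence its norm in $\bA_\sigma$ is at most $C^{l+1}$, with a larger $C$. Summing the series and using submultiplicativity gives \eqref{taylor}.
\end{proof}

The next lemma inverts the long wave operator $\cW$. Let $\Pi_\e$ be the projection on the modes $|j|\le g\nu^2/(16\e)$.

\begin{lemma}[Long waves]\label{lem:long}
For every scalar $f\in\bA_\sigma$ there is a solution $\varphi$ of $\cW\varphi=\Pi_\e f$, with $\varphi_0(0)=\varphi_0'(0)=0$, such that the vector $P$ in \eqref{PS} satisfies $\|P\|_\sigma\le C\|f\|_\sigma$. The constant depends only on $g$.
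\end{lemma}

\begin{proof}
For $j=0$ we integrate $\e\varphi_0''=gf_0$ twice from $T=0$. Let $0<|j|\le g\nu^2/(16\e)$, and put $\varpi:=\sqrt{g|j|/\e}$. Integrating along segments from the lower and upper corners of $D_\sigma$, define
\[
u_\pm(T):=\int_{\mp\im\nu\sigma}^Te^{\pm\im\varpi(T-T')}f_j(T')\,\de T',\qquad
\varphi_j:=\frac{g}{2\im\e\varpi}(u_+-u_-).
\]
Then $\varphi_j'=\frac g{2\e}(u_++u_-)$ and $|j|\varphi_j+\frac\e g\varphi_j''=f_j$.

On these segments $\pm\Im(T-T')\ge|T-T'|/\sqrt2$, so the kernel is at most $e^{-\varpi|T-T'|/\sqrt2}$. The weights at $T$ and $T'$ differ at most by the factor $e^{\sqrt2|j||T-T'|/\nu}$. The bound on $|j|$ says that $\sqrt2|j|/\nu\le\varpi/(2\sqrt2)$. Hence the weighted supremum of $u_\pm$ is at most $3/\varpi$ times that of $f_j$. It follows that the weighted suprema of $j\varphi_j$, $\e j\varphi_j'$ and $\e\varphi_j''$ are at most $3$, $3\sqrt{g\e|j|}\le g$ and $4g$ times that of $f_j$.
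\end{proof}

\begin{proposition}\label{prop:iter}
If $\nu$ is small enough, the following holds.
\begin{enumerate}
\item The system \eqref{Wh} has a real analytic solution $(k^W,I^W)$ on $\T\times(-3\nu\rho,3\nu\rho)$ with data $(k^0,I^0)$. Let $Y^W,\omega^W$ be the corresponding waves, $v^W:=(Y^W,(\omega^W/k^W)\cH_\theta Y^W,\omega^W,0)$ and $z^W:=(v^W,k^W,0,0,0,0)$. Then $\|z^W-z^0\|_{3\rho}\le C\nu$.
\item For all small $\e$ there is a pair $(v,\varphi)$, with $\varphi_0'(0)=0$, whose jet and residual satisfy
\[
\|z-z^W\|_\rho\le C_\nu\,\e,\qquad \|\sF(v,\varphi)\|_\rho\le C_\nu\,2^{-\rho\nu^3/\e}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof $C$ does not depend on $\nu$.

1. Let $\sF^0(v)$ denote the first four components of \eqref{FG}, with $k$ given by \eqref{kdef} and with $P=S=0$. By Lemma \ref{lem:spaces}, $\|\sF^0(v^0)\|_{3\rho}\le C\nu$, and the map $v\mapsto v-\sL^{-1}\sF^0(v)$ is a contraction of a ball of radius $C\nu$ around $v^0$ in $\bA_{3\rho}$. Let $v^W$ be its fixed point. Let $k^W$ be given by \eqref{kdef}, and let $I^W$ be the value of $\cI$.

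Fix a real point $(X,T)$. By Lemma \ref{lem:structure}, $v^W$ solves
\[
\cB_0=\lambda Y_\theta^0,\qquad\av{YY^0_\theta}=0,\qquad\pa_\omega\cL=I^W,\qquad\text{with }k=k^W .
\]
The wave of the family with parameters $(k^W,I^W)$, which is even, solves the same equations with $\lambda=0$. Both solutions are $\cO(\nu)$-close to $v^0(X)$. So they coincide, by Lemma \ref{lem:border} and the uniqueness part of the implicit function theorem. The fourth equation and \eqref{kdef} are then the integrated form of \eqref{Wh}.

2. Put $\Delta:=\e/\nu^3$ and $\sigma_i:=2\rho-i\Delta$. We start from the pair $(v^W,0)$. By \eqref{derivs}, its jet $z_0$ satisfies $\|z_0-z^W\|_{\sigma_0}\le C_\nu\e$. All five components of \eqref{FG} vanish at $z^W$, so the residual $f^{(0)}$ satisfies $\|f^{(0)}\|_{\sigma_0}\le C_\nu\e$.

Suppose that after $i$ steps we have a pair with jet $z_i$ and residual $f^{(i)}$ in $\bA_{\sigma_i}$. We add to it a correction $(\dot v,\dot\varphi)$, chosen as follows. Lemma \ref{lem:long} with $\sigma=\sigma_i$ gives $\dot\varphi$ such that $\cW\dot\varphi=\Pi_\e f_5^{(i)}$. By Lemma \ref{lem:structure} there is then a unique $\dot v$ such that
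\[
f^{(i)}+\sG'(\dot v,0,\dot P,\cH_X\dot P,0,0)=\big(0,0,0,0,(1-\Pi_\e)f_5^{(i)}\big),
\]
and we have
\[
\|\dot v\|_{\sigma_i}+\|\dot P\|_{\sigma_i}\le C\|f^{(i)}\|_{\sigma_i}.
\]
By \eqref{kdef}, \eqref{derivs} and the choice of $\Delta$, the remaining parts of the increment of the jet are smaller:
\[
\|\dot k\|_{\sigma_{i+1}}+\|\dot S\|_{\sigma_{i+1}}\le C\nu\|f^{(i)}\|_{\sigma_i}.
\]
The modes that were not corrected are reduced by the loss of analyticity:
\[
\|(1-\Pi_\e)f_5^{(i)}\|_{\sigma_{i+1}}\le e^{-g/(16\nu)}\|f^{(i)}\|_{\sigma_i}\le C\nu\|f^{(i)}\|_{\sigma_i}.
\]
As long as $z_i$ and $z_{i+1}$ are within distance $\nu$ of $z^W$, they are within distance $C\nu$ of $z^0$. Then \eqref{FG}, \eqref{taylor} and the first bound in \eqref{derivs} give
\[
\|f^{(i+1)}\|_{\sigma_{i+1}}\le C\nu\|f^{(i)}\|_{\sigma_i}.
\]
We fix $\nu$ so that $C\nu\le\frac12$. The residuals then decrease geometrically, and $\|z_{i+1}-z^W\|_{\sigma_{i+1}}\le C_\nu\e$. This is less than $\nu$ for small $\e$, so the induction continues. We stop after $\lfloor\rho/\Delta\rfloor$ steps.
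\end{proof}

From now on $\nu$ is fixed, and $T_1:=\nu\rho/2$. For $T\in[0,T_1]$, the functions in Proposition \ref{prop:iter} and their derivatives in $X,T$ obey the same bounds pointwise in the strip $|\Im X|\le\rho/4$. Moreover $\Re k\ge1/C$ in this strip.

\begin{lemma}\label{lem:clean}
For real $X$ and $T\in[0,T_1]$, the pair in Proposition \ref{prop:iter} satisfies $\cK,\cB=\cO(e^{-\gamma/\e})$ in $H^{s-1}(\T)$ and $\varphi_T=\cO(\e)$. The same bounds hold for their derivatives in $X$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:iter}, the functions $\cK$, $\cB-\lambda Y^0_\theta$ and $\pa_T\cI+\pa_X\cJ$ are exponentially small. Lemma \ref{lem:action} applies, because $Z_\alpha$ is close to that of a wave. It shows that $\lambda\av{Y^0_\theta N^\alpha}$ is exponentially small. Since $N^\alpha=Y^0_\theta+\cO(\nu)+\cO(\e)$, the factor $\av{Y^0_\theta N^\alpha}$ is bounded from below. Hence $\lambda$ is exponentially small, and so is $\cB$.

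Since $\|\varphi_X\|_\rho\le C\e$, we have $\varphi_T=\varphi_0'(T)+\cO(\e)$. Now $\cK=\sD_t(yx_\alpha)-\sD_\alpha(yx_t+\sH\psi)$. So the mean of $yx_\alpha$ in $(\theta,X)$ is constant in $T$, up to an exponentially small error. By \eqref{ids}, this mean equals $-\varphi_0'(T)/g+\cO(\e)$. As $\varphi_0'(0)=0$, we conclude that $\varphi_0'=\cO(\e)$.
\end{proof}

\subsection{Return to the physical variables}

Let $\bar k/\e\in\N$, and let
\[
\Theta^\e(X,T):=\int_0^Xk^0\,\de X'-\int_0^T\omega\,\de T' ,
\]
where $\omega$ is the one in item 2 of Proposition \ref{prop:iter}. Then $\Theta^\e_X=k$ and $\Theta^\e_T=-\omega$. For a function $f(\theta,X,T)$ we put
\[
f^\e(\alpha,t):=f\big(\Theta^\e(\e\alpha,\e t)/\e,\ \e\alpha,\ \e t\big).
\]
This function is defined on $\T_\e:=\R/(2\pi/\e)\Z$. We have $\pa_\alpha f^\e=(\sD_\alpha f)^\e$ and $\pa_tf^\e=(\sD_tf)^\e$. Sobolev norms on $\T_\e$ are not normalized, so the constants in the Sobolev embeddings do not depend on $\e$.

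\begin{lemma}\label{lem:hilbert}
Fix $T\in[0,T_1]$. Let $f$ be bounded and holomorphic in a strip $|\Im X|\le\rho'\le\rho/4$, with values in $H^1(\T)$. Then for every $r$
\[
\|\cH f^\e-(\sH f)^\e\|_{H^r(\T_\e)}\le C_r\,e^{-\gamma/\e}\sup\|f\|_{H^1},
\]
where $\gamma>0$ and $C_r$ depend on $\rho'$.
\end{lemma}

\begin{proof}
Write $f=\sum_l f_l(X)e^{\im l\theta}$. The term $l=0$ gives no error. For $l\ge1$ the error comes from the Fourier coefficients of index $j\le0$ of the $2\pi$-periodic function $f_l(X)e^{\im l\Theta^\e(X)/\e}$. Shift the contour to $\Im X=\rho'$, where $\Im\Theta^\e\ge\rho'/C$. This bounds the coefficient by $e^{-l\rho'/(C\e)}e^{-|j|\rho'}\sup\|f\|_{H^1}$. The case $l\le-1$ is symmetric. Summing in $l$ and $j$ proves the lemma.
\end{proof}

We define the approximate solution by $y^\ap:=y^\e$ and $\psi^\ap:=\psi^\e$, with $y,\psi$ as in \eqref{ansatz}. The functions $x^\ap$, $Z^\ap$, $R^\ap$ are obtained from them as in Section \ref{sec:intro}, with the true Hilbert transform.

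Put $F:=\log Z_\alpha$. We call \emph{expression} any function obtained from $F$ and $R$ by finitely many sums, products, exponentials, complex conjugations, $\alpha$-derivatives and Hilbert transforms.

\begin{proposition}\label{prop:approx}
Fix an integer $r$ and a finite list of expressions. If $s$ is large enough and $\e$ is small, then for $0\le t\le T_1/\e$:
\begin{enumerate}
\item $(y^\ap,\psi^\ap)$ solves \eqref{WW} up to errors $\cO(e^{-\gamma/\e})$ in $H^r(\T_\e)$;
\item $F^\ap$ and $R^\ap$ are holomorphic with zero mean, and each expression in the list, evaluated at $(F^\ap,R^\ap)$, is bounded in $W^{r,\infty}$ uniformly in $\e$;
\item $|x^\ap-\alpha|\le C$, and \eqref{approx} holds for the approximate solution, with $r$ in place of $m$, with $(k,I)=(k^W,I^W)$, and with $\Theta_1:=(\Theta^\e-\Theta)/\e$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:hilbert}, the functions $x^\ap-\alpha$ and $\cH\psi^\ap$, and their derivatives in $\alpha$ and $t$, agree with their two-scale counterparts up to exponentially small errors. For the time derivatives, apply the lemma to $\sD_ty$. Item 1 then follows from Lemma \ref{lem:clean}, and item 3 from Proposition \ref{prop:iter} and Lemma \ref{lem:clean}. Note that $\Theta_1=-\e^{-1}\pa_T^{-1}(\omega-\omega^W)$ is bounded with its derivatives.

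By item 3, $Z_\alpha^\ap$ does not vanish and has winding number zero. So its holomorphic extension has no zeros, and $F^\ap,R^\ap$ are holomorphic with zero mean. Each of them has the form $f^\e+\cO(e^{-\gamma/\e})$, with $f$ bounded and holomorphic in a strip. The operations that define expressions preserve this form, by Lemma \ref{lem:hilbert}, after reducing the strip and the Sobolev index. This proves item 2.
\end{proof}

\section{Energy Estimates}\label{sec:energy}

We now compare the approximate solution with an exact one. In this section the subscripts $\alpha,t$ are ordinary derivatives, and all norms are taken on $\T_\e$.

\subsection{The equation for the curvature}

Consider a smooth solution of \eqref{WW}, and write $F=\tau+\im\beta$. Then $J=e^\tau$ and $\tau=\cH\beta$. The function $Z_t/Z_\alpha$ is holomorphic with purely imaginary mean, and its imaginary part is $|D|\psi/J^2=\Im(\overline R/Z_\alpha)$. It follows that
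\begin{equation}\label{b}
D_tZ=\overline R,\qquad D_t:=\pa_t+b\,\pa_\alpha,\qquad
b:=\Re\big[(1+\im\cH)(\overline Re^{-F})\big]=\Re\big(\overline R+\im[\cH,\overline R]e^{-F}\big).
\end{equation}
The second equation in \eqref{WW} reads $D_t\psi=\frac12|R|^2-gy+\kappa\chi$. Differentiating it in $\alpha$, and using $\psi_\alpha=\Re(RZ_\alpha)$, we obtain
\begin{equation}\label{euler}
Z_\alpha(D_tR-\im g)=\kappa(\pa_\alpha-\im|D|)\chi-\im A
\end{equation}
for a real function $A$. Now $Z_\alpha D_tR=Z_\alpha R_t-Z_tR_\alpha+\overline RR_\alpha$. Hence $\overline RR_\alpha+\im(A-g)$ is holomorphic with zero mean. Applying $1+\im\cH$ and taking the imaginary part gives Wu's formula \cite{Wu}
\begin{equation}\label{A}
A=g-\Re[\cH,\overline R]R_\alpha=g+\frac1{2\pi}\int_\R\frac{|R(\alpha)-R(\alpha')|^2}{(\alpha-\alpha')^2}\,\de\alpha'\ \ge\ g .
\end{equation}

Let $\pa_\ell:=J^{-1}\pa_\alpha$ be the arc length derivative, so that $\chi=\pa_\ell\beta$. Define the expressions
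\[
\Omega=p+\im q:=e^{-F}\overline R_\alpha,\qquad \zeta:=\pa_\ell q-p\chi,\qquad \Lambda:=J^{-1}\big(A+\kappa|D|\chi\big).
\]
Equations \eqref{b} and \eqref{euler} give
\begin{equation}\label{FR}
D_tF=\Omega-b_\alpha,\qquad D_t\overline R=-\im g+e^{\im\beta}\big(\kappa\pa_\ell\chi+\im\Lambda\big),\qquad [D_t,\pa_\ell]=-p\,\pa_\ell .
\end{equation}
Since $\Omega=e^{-\im\beta}\pa_\ell\overline R$, we get $D_t\Omega=-\Omega^2+(\pa_\ell+\im\chi)(\kappa\pa_\ell\chi+\im\Lambda)$, that is,
\[
D_tp=q^2-p^2+\kappa\pa_\ell^2\chi-\chi\Lambda,\qquad D_tq=-2pq+\pa_\ell\Lambda+\kappa\chi\pa_\ell\chi .
\]
When we compute $D_t\zeta$, the two terms $\kappa\chi\pa_\ell^2\chi$ cancel, and we find
\begin{equation}\label{curv}
D_t\chi=\zeta,\qquad
D_t\zeta=\pa_\ell^2\Lambda+\kappa(\pa_\ell\chi)^2+\chi^2\Lambda-2\pa_\ell(pq)-p\,\pa_\ell q-(q^2-p^2)\chi-p\zeta .
\end{equation}

This derivation uses only the operations that define expressions, and the fact that $F$ and $R$ are holomorphic. By Proposition \ref{prop:approx}, the approximate solution therefore satisfies \eqref{b}, \eqref{FR} and \eqref{curv} up to errors $\cO(e^{-\gamma/\e})$, in any prescribed Sobolev norm.

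\subsection{Estimate of the difference}

Fix an integer $n\ge4$, and then $s$ large. For an expression $f$ we write $\delta f:=f-f^\ap$, and we set
\[
\cD:=\|\delta F\|_{H^{n+1+d}}+\|\delta R\|_{H^{n+2}} .
\]

\begin{proposition}\label{prop:energy}
There is $C>0$ such that the following holds for all small $\e$. Let $(y,\psi)$ be a smooth solution of \eqref{WW} on $[0,t_1]$, with $t_1\le T_1/\e$. Assume that $\cD\le1$ on $[0,t_1]$, and that the initial datum is within $2e^{-\gamma/\e}$ of $(y^\ap,\psi^\ap)(0)$ in $H^{n+4}$. Then
\[
\cD(t)\le Ce^{Ct-\gamma/\e},\qquad 0\le t\le t_1 .
\]
\end{proposition}

We need two commutator estimates.

\begin{lemma}\label{lem:comm}
For integers $r\ge1$, with constants independent of $\e$,
\begin{equation}\label{comm}
\|[\cH,f]h\|_{H^r}\le C\|f\|_{H^r}\big(\|h\|_{L^\infty}+\|\cH h\|_{L^\infty}\big),\qquad
\|[\cH,f]h\|_{H^r}\le C\|f\|_{W^{r+2,\infty}}\|h\|_{H^{-1}} .
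\end{equation}
\end{lemma}

\begin{proof}
A frequency $\xi$ of $f$ and a frequency $\eta$ of $h$ contribute to the commutator only if $|\eta|\le|\xi|$ and $|\xi+\eta|\le|\xi|$. Let $f=\sum_{i\ge0}f_i$ be an inhomogeneous dyadic decomposition. Then $[\cH,f_i]h$ has its spectrum in a ball of radius $C2^i$, and it is unchanged if $h$ is smoothly truncated to frequencies $\le C2^i$. Its $L^2$ norm is therefore bounded both by $C\|f_i\|_{L^2}(\|h\|_{L^\infty}+\|\cH h\|_{L^\infty})$ and by $C2^i\|f_i\|_{L^\infty}\|h\|_{H^{-1}}$. As $r>0$, summing in $i$ gives \eqref{comm}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
\emph{Step 1: regularity of the coefficients.}
We say that an expression $f$ has \emph{class} $r\ge1$ if $\|\delta f\|_{H^r}\le C\cD$. By Proposition \ref{prop:approx}, $f^\ap$ is bounded with as many derivatives as we need. So an expression of class $r$ is bounded in $W^{r-1,\infty}$, and multiplication by it is bounded on $H^{r'}$ for $0\le r'\le r$.

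Sums, products, exponentials and $\cH$ preserve the class, and $\pa_\alpha$ lowers it by one. If $f$ has class $r$ and $h$ has class $1$, then $[\cH,f]h$ has class $r$. This follows from \eqref{comm} and $\delta([\cH,f]h)=[\cH,\delta f]h+[\cH,f^\ap]\delta h$. Using \eqref{b} and \eqref{A}, we obtain the classes
\[
F:\ n+1+d,\qquad R,\,b,\,A:\ n+2,\qquad p,\,q:\ n+1,\qquad \chi:\ n+d,\qquad \zeta,\,\Lambda:\ n .
\]
By \eqref{FR}, $\pa_tF$ and $\pa_tR$ are given by expressions of class $n$. In particular $\pa_tJ$ and $\pa_tA$ are bounded, and
\begin{equation}\label{low}
\|\pa_t\delta F\|_{L^2}+\|\pa_t\delta R\|_{L^2}\le C\cD+Ce^{-\gamma/\e}.
\end{equation}

On the right-hand side of the second equation in \eqref{curv}, all terms except $\pa_\ell^2\Lambda$ have class $n$. Modulo expressions of class $n$, we have $\pa_\ell^2(A/J)=-AJ^{-3}\tau_{\alpha\alpha}$ and
\[
\tau_{\alpha\alpha}=\pa_\alpha\big(J\cH\chi+[\cH,J]\chi\big)=J|D|\chi .
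\]
If $\kappa>0$, then $|D|\chi$ itself has class $n$. Put $\mathcal N:=J^{-1}|D|$. Subtracting the equations for the approximate solution, we get
\begin{equation}\label{diff}
D_t\delta\chi=\delta\zeta+h_1,\qquad
D_t\delta\zeta=h_2+\begin{cases}\kappa\,\pa_\ell^2\mathcal N\,\delta\chi,&\kappa>0,\\ -AJ^{-2}|D|\,\delta\chi,&\kappa=0,\end{cases}
\end{equation}
where $D_t$, $\pa_\ell$, $\mathcal N$, $A$, $J$ are those of the exact solution, and
\[
\|h_1\|_{H^{n+2}}+\|h_2\|_{H^n}\le C\cD+Ce^{-\gamma/\e}.
\]
Indeed, $h_1$ is $-\delta b\,\pa_\alpha\chi^\ap$ plus the error. In $h_2$, the differences of the coefficients multiply derivatives of $\chi^\ap$ and $\zeta^\ap$. They contain at most $2d$ derivatives of $\delta\tau$, so they are controlled in $H^n$.

\smallskip
\emph{Step 2: the differentiated system.}
Set
\[
u:=\pa_\ell^{n+d}\delta\chi,\qquad w:=\pa_\ell^n\delta\zeta,\qquad \cD_+:=\cD+\|u\|_{H^{1/2}} .
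\]
The operator $\pa_\ell^{n+d}$ is $J^{-n-d}\pa_\alpha^{n+d}$ plus lower order terms with coefficients of class at least $2$. Hence $\|\delta\chi\|_{H^{n+d+1/2}}\le C\cD_+$. We claim that
\begin{equation}\label{sys}
D_tu=\pa_\ell^d\,w+h_3,\qquad
\mathsf a\,D_tw=h_4+\begin{cases}\pa_\alpha(J^{-1}|D|u),&\kappa>0,\\ -|D|u,&\kappa=0,\end{cases}
\end{equation}
where $\mathsf a:=J/\kappa$ if $\kappa>0$, $\mathsf a:=J^2/A$ if $\kappa=0$, and
\[
\|h_3\|_{H^{1/2}}+\|h_4\|_{L^2}\le C\cD_++Ce^{-\gamma/\e}.
\]
To see this, apply $\pa_\ell^{n+d}$ and $\pa_\ell^n$ to the two equations in \eqref{diff}. By \eqref{FR}, the commutator $[D_t,\pa_\ell^l]$ is a combination of the operators $(\pa_\ell^ip)\,\pa_\ell^{l-i}$ with $0\le i<l$. For $l\le n+1$ their coefficients have class at least $1$, so these terms can be included in $h_3$ and $h_4$.

Let $\kappa=0$. The only term in $[\pa_\ell^n,AJ^{-2}|D|]\delta\chi$ which is not obviously bounded by $C\|\delta\chi\|_{H^n}$ is $AJ^{-2}[J^{-n},\cH]\pa_\alpha^{n+1}\delta\chi$. The second estimate in \eqref{comm} bounds it.

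Let $\kappa>0$. Then $[\pa_\ell,\mathcal N]=\pa_\ell[J^{-1},\cH]\pa_\alpha$, and so
\[
\pa_\ell^{n+2}\mathcal N\delta\chi-\pa_\ell\mathcal Nu=\sum_{i=0}^n\pa_\ell^{n+2-i}\,[J^{-1},\cH]\,\pa_\alpha\pa_\ell^i\delta\chi .
\]
For $i<n$ the function $\pa_\alpha\pa_\ell^i\delta\chi$ is bounded in $H^1$ by $C\cD$. Since $J^{-1}$ has class $n+2$, the commutator is bounded in $H^{n+2}$ by $C\cD$: we use the first estimate in \eqref{comm} for $\delta(J^{-1})$ and the second for $(J^\ap)^{-1}$. For $i=n$ we use the second estimate with $r=2$. This proves \eqref{sys}.

\smallskip
\emph{Step 3: the energy.}
Define
\[
E:=\int_{\T_\e}\big(\mathsf a\,w^2+u|D|u\big)\,\de\alpha+\|\delta F\|_{L^2}^2+\|\delta R\|_{L^2}^2 .
\]
The weight $\mathsf a$ is bounded from above and below, by \eqref{A}, and $D_t\mathsf a$ and $b_\alpha$ are bounded. When we differentiate $E$, the principal terms in \eqref{sys} cancel. The transport term satisfies, by \eqref{comm},
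\[
\Big|\int b\,u_\alpha\,|D|u\,\de\alpha\Big|=\frac12\Big|\int u\,\pa_\alpha[b,\cH]u_\alpha\,\de\alpha\Big|\le C\|u\|_{L^2}^2 .
\]
Together with \eqref{low}, this gives
\begin{equation}\label{dE}
\frac{\de E}{\de t}\le C\cD_+^2+Ce^{-2\gamma/\e}.
\end{equation}

It remains to show that $\cD_+^2\le CE$. Let $\cD_-$ be defined like $\cD$, with $n-1$ in place of $n$. The classes in Step 1 also hold at that level. Hence $\|u\|_{H^{-1}}+\|\delta\zeta\|_{H^{n-1}}\le C\cD_-$, and therefore
\[
\|u\|_{H^{1/2}}+\|\delta\chi\|_{H^{n+d}}+\|\delta\zeta\|_{H^n}\le C\big(\sqrt E+\cD_-\big).
\]
We now use, in this order, the identities
\[
\beta_\alpha=J\chi,\qquad \tau=\cH\beta,\qquad q_\alpha=J(\zeta+p\chi),\qquad
p=-\cH q+\Im[\cH,e^{-F}]\overline R_\alpha,\qquad \overline R_\alpha=e^F\Omega .
\]
The fourth one follows from $\cH\overline R_\alpha=-\im\overline R_\alpha$. They give the same bound for $\|\delta F\|_{H^{n+1+d}}$, then for $\|\delta q\|_{H^{n+1}}$ and $\|\delta p\|_{H^{n+1}}$, and finally for $\|\delta R\|_{H^{n+2}}$. Thus $\cD_+\le C(\sqrt E+\cD_-)$. By interpolation, $\cD_-\le\eta\cD+C_\eta\sqrt E$ for any $\eta>0$. So $\cD_+\le C\sqrt E$.

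The assumption on the initial datum gives $E(0)\le Ce^{-2\gamma/\e}$. The proposition follows from \eqref{dE} and Gronwall's lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We use the standard local theory for periodic deep water waves, with or without surface tension (see \cite{AM}, and \cite{Wu,HIT} for $\kappa=0$), in the following form. There is an integer $n_0$ such that smooth periodic irrotational data, with a surface that does not intersect itself, give rise to a unique smooth solution. This solution can be continued as long as $F$ and $R$ stay bounded in $H^{n_0}$ and the chord-arc constant
\[
\inf_{\alpha\ne\alpha'}\frac{|Z(\alpha)-Z(\alpha')|}{|\alpha-\alpha'|}
\]
stays away from zero. The Taylor sign condition holds by \eqref{A}. We apply this result for each fixed $\e$, so no uniformity in the period is needed.

Take $n:=\max\{4,n_0,m+1\}$ and $m':=n+4$. Then take $s$ large enough for Propositions \ref{prop:approx} and \ref{prop:energy}. With the constants $C,\gamma$ of Proposition \ref{prop:energy}, set
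\[
T_0:=\min\{T_1,\ \gamma/(2C)\}.
\]
Consider any smooth initial datum within $2e^{-\gamma/\e}$ of $(y^\ap,\psi^\ap)(0)$ in $H^{m'}$.

As long as the solution exists, $\cD\le1$ and $t\le T_0/\e$, Proposition \ref{prop:energy} gives $\cD\le Ce^{-\gamma/(2\e)}$. By \eqref{b}, $y_t=\Im(\overline R-be^F)$ is an expression of class $n+1$. Integrating in time, we see that $y-y^\ap$ and $x-x^\ap=\cH(y-y^\ap)$ are exponentially small in $H^{n+1}$. By Proposition \ref{prop:approx}, the solution then satisfies \eqref{approx} and $|x-\alpha|\le C$.

These two bounds control the chord-arc constant, also at $t=0$. If $|\alpha-\alpha'|\ge4C$, then $|x(\alpha)-x(\alpha')|\ge|\alpha-\alpha'|/2$. On any interval of length $4C$, the function $Z_\alpha$ is $\cO(\e)$-close to that of a single wave, taken from a compact part of the family. The chord-arc constants of these waves have a positive lower bound.

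For small $\e$, the solution therefore continues up to $t=T_0/\e$ with these bounds. Choosing one smooth datum within $e^{-\gamma/\e}$ of $(y^\ap,\psi^\ap)(0)$ gives both parts of the theorem. \qed

\appendix
\section{Nondegeneracy of Stokes waves and Wilton ripples}\label{app}

Here we prove Theorem \ref{thm:ex}. Write $Y=A_0+\Re\sum_{j\ge1}A_je^{\im j\theta}$. The quadratic part of \eqref{lagr} is
\[
-\frac g2A_0^2+\frac14\sum_{j\ge1}d_j|A_j|^2,\qquad d_j:=\frac{j\omega^2}k-g-\kappa j^2k^2 .
\]
Near a point $(k,\omega)$ where $d_1=0$, the Lyapunov--Schmidt reduction eliminates $A_0$ and all the modes with $d_j\ne0$. It gives an analytic reduced Lagrangian $\cL_r$, invariant under translations and reflection, whose critical points correspond to the small solutions of \eqref{steady}. At these points $I=\pa_\omega\cL_r$, and the linearized equations in Definition \ref{def:nd} are equivalent to the corresponding equations for $\cL_r$.

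\paragraph{Non-resonant waves.}
If $d_1=0$, then $d_j=0$ for some $j\ge2$ exactly when $g=j\kappa k^2$. Otherwise $\cL_r=\frac14d_1\varrho+\cO(\varrho^2)$ is a function of $\varrho:=|A_1|^2$, $k$ and $\omega$, and the waves solve $\pa_\varrho\cL_r=0$. The Jacobian determinant of $(\pa_\varrho\cL_r,\pa_\omega\cL_r)$ with respect to $(\varrho,\omega)$ tends to $-(\pa_\omega d_1/4)^2\ne0$ as $\varrho\to0$. This proves item 1.

\paragraph{Stokes waves.}
For $\kappa=0$, Buffoni, Dancer and Toland constructed a continuous curve of waves, parametrized by $(0,\infty)$, which extends the branch of small amplitude and approaches a wave with a stagnation point. It has a real analytic reparametrization near each of its points \cite[Chapters 9--11]{BT}. In such a parameter, $\sL_0$ is an analytic family of Fredholm operators of index zero. Locally, the set where it is not invertible is therefore either discrete or a whole interval. By item 1, $\sL_0$ is invertible at the beginning of the curve. By connectedness the second case never occurs. This proves item 2.

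\paragraph{Wilton ripples.}
Let $g=1$ and $\kappa=\frac12$, and let $(k,\omega)$ be near $(1,\mathtt c)$, where $d_1=d_2=0$. Up to terms containing $A_0$, which is $\cO(|A|^2)$ after the reduction, the cubic part of \eqref{lagr} is $-\frac{gk}2\av{Y^2|D|Y}+\frac{\kappa k^3}2\av{Y_\theta^2|D|Y}$. Hence
\[
\cL_r=\frac14\big(d_1|A_1|^2+d_2|A_2|^2\big)-\mathsf m\,\Re\big(A_1^2\overline{A_2}\big)+\cO(|A|^4),\qquad
\mathsf m:=\frac k2-\frac{k^3}8 ,
\]
and $\mathsf m=\frac38$ at $k=1$. At $(1,\mathtt c)$, the derivatives of $d_1,d_2$ in the direction $(\dot k,\dot\omega)$ are
\begin{equation}\label{ddot}
\dot d_1=2\mathtt c\,\dot\omega-\tfrac52\dot k,\qquad \dot d_2=4\mathtt c\,\dot\omega-7\dot k .
\end{equation}
So $(d_1,d_2)$ are local coordinates. We consider small $(d_1,d_2)\ne0$ with $d_2/d_1$ near $2$. On the line $k=1$ we have exactly $d_2=2d_1$.

Fix the translation by taking $A_1>0$. Without the remainder, $\cL_r$ has the critical point
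\[
A_2=\frac{d_1}{4\mathsf m},\qquad A_1^2=\frac{d_1d_2}{8\mathsf m^2},
\]
with critical value $d_1^2d_2/(64\mathsf m^2)$. Its Hessian there, in the variables $(A_1,\Re A_2,\Im A_2)$, is
\[
\begin{pmatrix}0&-2\mathsf mA_1&0\\-2\mathsf mA_1&d_2/2&0\\0&0&d_2/2\end{pmatrix},
\]
which is invertible. Rescale $A$ and $(d_1,d_2)$ by $|d_1|$. The implicit function theorem then gives a critical point of $\cL_r$, with $A_2$ real, which depends analytically on $(k,\omega)$. For $k=1$ it satisfies $A_2=\pm A_1/2+\cO(A_1^2)$, according to the sign of $d_1$. These are the two branches of Wilton ripples of \cite{RS,HMPS}.

At fixed $(k,\omega)$, the kernel of the linearized equation is spanned by $Y_\theta$. The critical value is
\[
\cL_*(k,\omega)=\frac{d_1^2d_2}{64\mathsf m^2}+\cO(d_1^4),
\]
and the second derivatives of the remainder are $\cO(d_1^2)$. At a point with $k=1$, the second derivative of $\cL_*$ in the direction $(\dot k,\dot\omega)$ is therefore
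\begin{equation}\label{hess}
\frac{d_1}{16\mathsf m^2}\Big[\dot d_1\big(\dot d_1+\dot d_2\big)+\cO(d_1)\big(\dot k^2+\dot\omega^2\big)\Big],
\end{equation}
with $\dot d_1,\dot d_2$ as in \eqref{ddot}. Taking $\dot k=0$ shows that $\pa_\omega I=\pa_\omega^2\cL_*\neq0$ along the family. So these waves are nondegenerate.

In the variables $(k,\omega)$ the system \eqref{Wh} reads $k_T+\omega_X=0$, $\pa_T\pa_\omega\cL_*-\pa_X\pa_k\cL_*=0$. Its characteristic speeds are the values of $V$ for which \eqref{hess} vanishes in the direction $(\dot k,\dot\omega)=(1,V)$. Up to $\cO(d_1)$, they are the simple roots of $\big(2\mathtt cV-\frac52\big)\big(6\mathtt cV-\frac{19}2\big)$. Since $\mathtt c^2=\frac32$, this gives \eqref{speeds} and proves item 3. \qed

\end{document}
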